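\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Lem}{Lemma}
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Example}[Lem]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gldim}{gl.dim}
\DeclareMathOperator{\GK}{GKdim}

\begin{document}

\begin{center}
{\bf Global dimension of primitive quotients and of quantized nilpotent orbit covers}
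\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\g$ be a complex semisimple Lie algebra. We determine all primitive quotients of $U(\g)$ of finite global dimension, and we compute that dimension. It is finite exactly when the central character is regular and the ideal is the smallest one with its $\tau$-invariant. We also prove that a filtered quantization of a covering of a nilpotent orbit has finite global dimension exactly when its central character is regular.
\end{abstract}

\begin{center}
{\bf Introduction}
\end{center}

Let $\g$ be a complex semisimple Lie algebra and let $I$ be a primitive ideal of $U:=U(\g)$. In this article we decide when $U/I$ has finite global dimension. We answer the same question for the quantizations of $X=\mathrm{Spec}\,\C[\tilde O]$, where $\tilde O$ is a connected finite \'etale covering of a nilpotent orbit. Finite global dimension is the noncommutative form of smoothness. For a symplectic resolution it is the condition which governs derived localization (cf.\ \cite{MN}).

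Fix a Borel subalgebra $\h\oplus\n$, with roots $\Phi\supset\Phi^+$ and Weyl group $W$. For $\lambda\in\h^*$ let $\Delta(\lambda)$ be the Verma module of highest weight $\lambda-\rho$, let $L(\lambda)$ be its simple quotient, and put $U_\lambda:=U/\Ann\Delta(\lambda)$. Every primitive quotient of $U$ is a quotient of some $U_\lambda$. We may take $\lambda$ {\em dominant}, that is, no $\langle\lambda,\alpha^\vee\rangle$ with $\alpha\in\Phi^+$ is a negative integer. We call $\lambda$ {\em regular} if none of these numbers is zero.

The answer for $U_\lambda$ itself is classical. After Stafford's work on $sl(2)$ \cite{St}, Hodges and Smith \cite{HS} proved that $\gldim U_\lambda<\infty$ for regular $\lambda$, and Joseph and Stafford \cite{JS} proved the converse. Localization also gives finiteness for the quotients which come from partial flag varieties at dominant regular weights. Musson and Van den Bergh \cite{MV} treated torus reductions of Weyl algebras, among which are some small primitive quotients in type $A$. Mazorchuk and Stroppel \cite{MS} introduced subcategories of $\cO$ attached to cells, which are close to the categories of \S 2, and noticed that their global dimension can be infinite. As far as we know, no criterion was available for a general primitive ideal, or even for a general maximal ideal.

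Let $\lambda$ be dominant and regular. Let $\Phi_\lambda:=\{\alpha\in\Phi\mid\langle\lambda,\alpha^\vee\rangle\in\mathbf Z\}$, with basis $\Pi_\lambda\subset\Phi^+$ and Weyl group $W_\lambda$. For $\tau\subset\Pi_\lambda$ we put
$$M_\tau:=\Delta(\lambda)\Big/\sum_{\alpha\in\tau}\Delta(s_\alpha\lambda),\qquad I_\tau:=\Ann M_\tau\subset U_\lambda .$$
The ideal $I_\tau$ is the smallest primitive ideal with $\tau$-invariant $\tau$ (cf.\ \cite{GJ}). Let $n$, $n_\lambda$ and $n_\tau$ be the numbers of positive roots in $\Phi$, in $\Phi_\lambda$ and in the subsystem generated by $\tau$. Our first result (Theorem \ref{main}) says that the $U_\lambda/I_\tau$ are the only primitive quotients of $U$ of finite global dimension, and that
$$\gldim U_\lambda/I_\tau=n+n_\lambda-2n_\tau .$$
Thus there are $2^{\sharp\Pi_\lambda}$ of them at a regular central character, and none at a singular one.

Our second result (Theorem \ref{cover}) is that a filtered quantization of $X$ has finite global dimension if and only if its central character is regular. We do not assume that $X$ has a symplectic resolution. In fact, there are factorial terminal singularities $X$ which are not quotient singularities and whose quantization has finite global dimension (Example \ref{joseph}).

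In \S 1 we treat singular central characters. Lenzing \cite{Le} observed that a nilpotent endomorphism has trace zero over a ring of finite global dimension. We apply this to the product of the positive coroots acting on $\n$-cohomology. In \S 2 we treat regular central characters. There a quotient of $U_\lambda$ gives a spectral sequence which has the shape of that of a fibration of a partial flag variety with $2$-connected fibre. If the global dimension is finite, the powers of an ample class force the fibre to be trivial.

In \S 3 we treat the coverings. Here the trace of \S 1 has to be twisted by an automorphism, which we construct over the base of the universal Poisson deformation. This section, unlike the first two, depends on the maximality of unipotent ideals \cite{LMM}, \cite{MM}. In \S 4 we give three examples.

\begin{center}
\S\ {\bf 1}. Singular central characters
\end{center}

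Let $G$ be the simply connected group with Lie algebra $\g$. By a {\em Dixmier algebra} with central character $\lambda$ we mean a nonzero algebra $B$ with a homomorphism $U_\lambda\to B$, such that $B$ is a finitely generated $U_\lambda$-module on each side and the adjoint action of $\g$ is locally finite. Then $B$ is noetherian and $G$ acts on it rationally. Its left, right and weak global dimensions coincide. Modules over such a $B$ are right modules unless otherwise stated.

A {\em twisted trace} on $B$ is a pair $(t,\sigma)$. Here $\sigma$ is an automorphism of $B$ which fixes the image of $U$ pointwise, and $t:B\to\C$ is a linear form with
$$t(1)=1,\qquad t(ab)=t(b\,\sigma(a))\quad(a,b\in B).$$
Every nonzero quotient $B$ of $U_\lambda$ has one with $\sigma=id$. Indeed, $B=B^G\oplus[\g,B]$ and $B^G=\C$, while $[B,B]=[\g,B]$ because $\g$ generates $B$.

Fix a twisted trace. Call a $\C$-linear map $\phi$ between $B$-modules {\em semilinear} if $\phi(xb)=\phi(x)\sigma(b)$. Let $P$ be a finitely generated projective module with a dual basis $(x_i,f_i)$, so that $x=\sum x_if_i(x)$. For a semilinear $\phi:P\to P$ put
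$$\tr(\phi):=\sum_i t\bigl(f_i(\phi(x_i))\bigr).$$
Let $P'$ have a dual basis $(y_j,g_j)$, let $u:P\to P'$ be $B$-linear, and let $v:P'\to P$ be semilinear. Then
$$\tr(vu)=\sum_{i,j}t\bigl(f_i(vy_j)\,\sigma(g_j(ux_i))\bigr)=\sum_{i,j}t\bigl(g_j(ux_i)\,f_i(vy_j)\bigr)=\tr(uv).$$
Taking $u=id$, we see that $\tr$ does not depend on the dual basis.

\begin{Lem}[cf.\ \cite{Le}]\label{lenzing}
Assume that $\gldim B<\infty$. Let $C^\bullet$ be a bounded complex of finitely generated projective modules, and let $\phi$ be a semilinear chain endomorphism which is nilpotent on cohomology. Then $\sum(-1)^q\tr(\phi\vert C^q)=0$.
\end{Lem}

{\em Proof}. A semilinear endomorphism of a finitely generated module $E$ is a $B$-linear map from $E$ to its twist by $\sigma$. It lifts to a finite resolution of $E$ by finitely generated projectives, uniquely up to a semilinear homotopy. Define its trace as the alternating sum of the traces of a lift. By the identity $\tr(vu)=\tr(uv)$, this depends neither on the lift nor on the resolution.

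If $E'\subset E$ is a stable submodule, we may choose the lift triangular on a horseshoe resolution. Hence the trace on $E$ is the sum of the traces on $E'$ and on $E/E'$. The sum in the lemma therefore equals $\sum(-1)^q\tr(\phi\vert H^q(C^\bullet))$. The kernels of the powers of $\phi$ form a finite filtration of $H^q(C^\bullet)$ by submodules, and $\phi$ is zero on the successive quotients. So every term vanishes. $\square$

\begin{Prop}\label{singular}
Let $B$ be a Dixmier algebra which has a twisted trace. If $\gldim B<\infty$, then its central character $\lambda$ is regular.
\end{Prop}

{\em Proof}. Assume that $\lambda$ is singular. Let $\g$ act on $B$ by left multiplication, and let $C^\bullet:=\bigwedge^\bullet\n^*\otimes B$ be the standard complex for $H^*(\n,B)$. It is a complex of free right $B$-modules of finite rank, and $U(\h)=\C[\h^*]$ acts on it by $B$-linear chain maps. By the Casselman--Osborne theorem \cite{CO}, the centre of $U$ acts on the cohomology through the Harish-Chandra homomorphism. Hence the cohomology is killed by an ideal of $\C[\h^*]$ whose zero set is $W\lambda-\rho$.

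Since $\lambda$ is singular, the polynomial
$$D(x):=\prod_{\alpha\in\Phi^+}\langle x+\rho,\alpha^\vee\rangle$$
vanishes on $W\lambda-\rho$. So it acts nilpotently on the cohomology. As $\sigma$ fixes the image of $U$, the map $1\otimes\sigma$ commutes with the differential and with $D$. Thus Lemma \ref{lenzing} applies to $\phi:=D\circ(1\otimes\sigma)$.

The space $\bigwedge^\bullet\n^*$ has a basis $e_S$ ($S\subset\Phi^+$), where $e_S$ has weight $-\alpha_S:=-\sum_{\alpha\in S}\alpha$. We have $\phi(e_S\otimes1)=e_S\otimes D(x-\alpha_S)$, where we regard polynomials as elements of $B$ through $U(\h)\to B$. The lemma gives
$$t\Bigl(\sum_{S\subset\Phi^+}(-1)^{\sharp S}D(x-\alpha_S)\Bigr)=0 .$$
The sum is obtained by applying $n$ difference operators to a polynomial of degree $n$. It is therefore the constant $\bigl(\prod_{\alpha>0}\partial_\alpha\bigr)\prod_{\alpha>0}\alpha^\vee$. In orthonormal coordinates this is a positive multiple of $p(\partial)p$, where $p=\prod_{\alpha>0}\alpha^\vee$ is a nonzero real homogeneous polynomial. Hence it is positive. This contradicts $t(1)=1$. $\square$

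\begin{center}
\S\ {\bf 2}. Primitive quotients
\end{center}

For a Dixmier algebra $B$, let $\cM(B)$ be the category of finitely generated $B$-modules with a compatible rational $G$-action. The letter $V$ always denotes a finite dimensional $G$-module. The objects $V\otimes B$ are projective in $\cM(B)$, and every object is a quotient of one of them. The next lemma is a standard averaging argument.

\begin{Lem}\label{average}
$B$ has finite global dimension if and only if $\cM(B)$ has.
\end{Lem}

{\em Proof}. Suppose that $P\in\cM(B)$ is projective as a $B$-module, and take a surjection $V\otimes B\to P$. Then $\Hom_B(P,V\otimes B)\to\Hom_B(P,P)$ is a surjection of rational $G$-modules, so it is surjective on invariants. Hence $P$ is projective in $\cM(B)$. This proves one direction.

Conversely, let $\cM(B)$ have global dimension $m<\infty$. Every rational equivariant $B$-module is a directed union of objects of $\cM(B)$, so it has flat dimension at most $m$ over $B$. Let $E$ be any $B$-module. Regard $\tilde E:=\C[G]\otimes E$ as a space of maps $f:G\to E$, and put
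$$(fb)(g):=f(g)\,(g\cdot b),\qquad(hf)(g):=f(gh)\qquad(b\in B,\ h\in G).$$
Then $\tilde E$ is a rational equivariant $B$-module. It is free over $\C[G]$, the actions of $\C[G]$ and $B$ commute, and its fibre at $1\in G$ is $E$. Tensor $\tilde E$ with a projective resolution of length $\dim G$ of the residue field of $\C[G]$ at $1$. We get a resolution of $E$ by direct summands of sums of copies of $\tilde E$. Hence $E$ has flat dimension at most $m+\dim G$. $\square$
\vspace{0.2cm}

Until Theorem \ref{main}, $\lambda$ is dominant and regular. Let $\Lambda$ be the weight lattice. We denote by $\cO$ the part of the BGG category (of left modules) whose weights lie in $\lambda+\Lambda$. It is the sum of the blocks $\cO_\mu$, where $\mu\in\lambda+\Lambda$ is dominant and $\cO_\mu$ has the simple objects $L(w\mu)$, $w\in W_\lambda$. Let $\cO^\tau\subset\cO$ be the Serre subcategory generated by the $L(\nu)$ with $\langle\nu,\alpha^\vee\rangle>0$ for all $\alpha\in\tau$. Put $\cO^\tau_\mu:=\cO^\tau\cap\cO_\mu$ and $L_0:=L(\lambda)$. We use three known results.
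\vspace{0.2cm}

(A) (\cite{BG}, Theorem 5.9.) An object $E$ of $\cM(U_\lambda)$ is the same thing as a Harish-Chandra bimodule with right central character $\lambda$. The functor $E\mapsto E\otimes_U\Delta(\lambda)$ is an equivalence $\cM(U_\lambda)\to\cO$ which commutes with $V\otimes-$. In particular, $I\mapsto I\Delta(\lambda)$ is an isomorphism from the lattice of ideals of $U_\lambda$ to the lattice of submodules of $\Delta(\lambda)$. So $\Delta(\lambda)/I_\tau\Delta(\lambda)=M_\tau$.
\vspace{0.2cm}

(B) (\cite{So}, Theorem 11.) Let $\g'$ be the semisimple Lie algebra with root system $\Phi_\lambda$, and let $\mu'$ be the integral weight of $\g'$ defined by $\mu$. Then $\cO_\mu$ is equivalent to the block $\cO_{\mu'}$ of $\g'$, and $\Delta(w\mu)$, $L(w\mu)$ correspond to $\Delta(w\mu')$, $L(w\mu')$.

Thus $\cO^\tau_\mu$ corresponds to the $\mu'$-component of a parabolic category of $\g'$, and $M_\tau$ corresponds to the dominant parabolic Verma module, which is projective there (\cite{Hu}, Chapter 9). We also obtain the following facts from the integral case.
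\begin{itemize}
\item $M_{\Pi_\lambda}=L_0$, and $\cO_\lambda^{\Pi_\lambda}$ consists of the direct sums of copies of $L_0$.
\item $L_0$ and the $L(s_\alpha\lambda)$, $\alpha\in\Pi_\lambda$, each occur once in $\Delta(\lambda)$.
\item If $L'$ is simple and $\Ext^1_{\cO}(L',L_0)\ne0$, then $L'=L(s_\alpha\lambda)$ with $\alpha\in\Pi_\lambda$.
\end{itemize}

(C) (\cite{BGS}, \S\S 3.3, 3.5, combined with (B).) Let $T'\subset B'\subset G'$ be a maximal torus, a Borel subgroup and a group for $\g'$. Then $\cO_\lambda$ is equivalent to the category of perverse sheaves on $G'/B'$ constructible for the Schubert cells. Here $L_0$ corresponds to $\C[n_\lambda]$ and $\Delta(\lambda)$ to $j_!\C[n_\lambda]$, where $j$ is the inclusion of the open cell. There is a projection $p:G'/B'\to Y$ to a partial flag variety, with fibres of dimension $n_\tau$, such that $p^*[n_\tau]$ identifies the analogous category on $Y$ with $\cO^\tau_\lambda$. On both varieties, the Ext groups in these abelian categories are the Hom groups in the derived category of sheaves.
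\vspace{0.2cm}

For a proper ideal $I\subset U_\lambda$, let $\cO(I)\subset\cO$ be the image of $\cM(U_\lambda/I)$ under (A). It is a full subcategory closed under subobjects, quotients and finite direct sums. If $M=\Delta(\lambda)/I\Delta(\lambda)$, then the $V\otimes M$ are projective in $\cO(I)$, and $\cO(I)$ consists of their quotients.

\begin{Lem}\label{parabolic}
The category $\cO^\tau$ is stable under the functors $V\otimes-$, it equals $\cO(I_\tau)$, and it has finite global dimension.
\end{Lem}

{\em Proof}. Use the basis $[\Delta(\nu)]$ to identify $K_0(\cO)\otimes\mathbf Q$ with the finitely supported functions on $\lambda+\Lambda$. By (B) and the character formula for parabolic Verma modules, the simple objects of $\cO^\tau$ span the space of functions which change sign under each $s_\alpha$, $\alpha\in\tau$. Hence an object lies in $\cO^\tau$ if and only if its class lies in this space. The functor $V\otimes-$ acts by convolution with a $W$-invariant function, so it preserves the space. This proves the first assertion.

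Since $M_\tau\in\cO^\tau$, we get $\cO(I_\tau)\subset\cO^\tau$. Conversely, take $E\in\cO^\tau$ and a surjection $V\otimes\Delta(\lambda)\to E$. The adjoint map $\Delta(\lambda)\to V^*\otimes E$ kills $\Delta(s_\alpha\lambda)$ for $\alpha\in\tau$, because $L(s_\alpha\lambda)$ does not occur in $V^*\otimes E$. So $E$ is a quotient of $V\otimes M_\tau$.

Finally, by (B) each $\cO^\tau_\mu$ is a highest weight category with at most $\vert W\vert$ simple objects. Its global dimension is at most $2\vert W\vert$. $\square$

\begin{Prop}\label{necessary}
Let $I\subset U_\lambda$ be a proper ideal such that $\Ext^i_{\cO(I)}(L_0,L_0)=0$ for all large $i$. Then $I=I_\tau$ for some $\tau\subset\Pi_\lambda$.
\end{Prop}

{\em Proof}. Put $M:=\Delta(\lambda)/I\Delta(\lambda)$, and let $\tau$ be the set of $\alpha\in\Pi_\lambda$ such that $L(s_\alpha\lambda)$ does not occur in $M$. We have an exact sequence
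$$0\to K\to M_\tau\to M\to0 .$$
By (A) it suffices to show that $K=0$.

Put $\cP:=\cO^\tau_\lambda$ and $\cC:=\cO(I)\cap\cO_\lambda$. By Lemma \ref{parabolic}, $\cC\subset\cP$. We may identify $\cP$ with the finite dimensional modules over a finite dimensional algebra $S$, and then $\cC$ consists of the modules over a quotient $\bar S$. Put $R^q:=\Ext^q_S(\bar S,L_0)\in\cC$. There is a change of rings spectral sequence
\begin{equation}\label{ss}
E_2^{i,q}=\Ext^i_{\cC}(L_0,R^q)\Longrightarrow\Ext^{i+q}_{\cP}(L_0,L_0)=H^{i+q}(Y,\C),
\end{equation}
where the last equality comes from (C). Put $f_q:=\dim\Ext^q_{\cP}(M,L_0)$.

\begin{Claim}
$R^q\cong L_0^{\oplus f_q}$.
\end{Claim}

{\em Proof}. If $P$ is projective in $\cC$, then $\Hom(P,R^q)=\Ext^q_{\cP}(P,L_0)$. Since $M$ is the projective cover of $L_0$ in $\cC$, the multiplicity of $L_0$ in $R^q$ is $f_q$.

Now let $P$ be the component of $V\otimes M$ in $\cO_\lambda$, and put $k:=\dim\Hom(P,L_0)$. By Lemma \ref{parabolic} for $\Pi_\lambda$, the component of $V^*\otimes L_0$ in $\cO_\lambda$ is a sum of copies of $L_0$. Their number is $\dim\Hom(M,V^*\otimes L_0)=k$. The functors $V\otimes-$ and $V^*\otimes-$ are exact and adjoint on $\cO^\tau$, so
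$$\dim\Hom(P,R^q)=\dim\Ext^q_{\cO^\tau}(M,V^*\otimes L_0)=kf_q .$$
The composition factors $L_0$ of $R^q$ already contribute $kf_q$ to the left hand side. Every simple object of $\cC$ is a quotient of such a $P$, so $R^q$ has no other composition factors. As $L_0$ has no self-extensions, the claim follows. $\square$

\begin{Claim}
$f_0=1$ and $f_1=f_2=0$. Moreover, $\dim\Ext^q_{\cP}(K,L_0)=f_{q+1}$ for $q\ge0$.
\end{Claim}

{\em Proof}. We have $\Hom(M,L_0)=\Hom(M_\tau,L_0)=\C$, and $M_\tau$ is projective in $\cP$. This gives $f_0=1$ and the last assertion. Each of $L_0$ and $L(s_\alpha\lambda)$, $\alpha\in\Pi_\lambda$, occurs once in $\Delta(\lambda)$. By the choice of $\tau$, each of them either occurs in $M$ or does not occur in $M_\tau$. So none of them occurs in $K$. By (B), $\Hom(K,L_0)=\Ext^1_{\cP}(K,L_0)=0$. $\square$

\begin{Claim}
$f_q=0$ for all $q>0$.
\end{Claim}

{\em Proof}. Put $d:=\dim Y$. The edge map $\Ext^*_{\cC}(L_0,L_0)\to H^*(Y,\C)$ of (\ref{ss}) is the ring homomorphism induced by $\cC\subset\cP$. By Claims 1 and 2 it is surjective in degree $2$. So its image contains an ample class, whose $d$-th power is nonzero. Hence $\Ext^{2d}_{\cC}(L_0,L_0)\ne0$.

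Let $a$ be the largest integer with $\Ext^a_{\cC}(L_0,L_0)\ne0$. It exists by assumption, and $a\ge2d$. Let $b$ be the largest integer with $f_b\ne0$. It exists by Lemma \ref{parabolic}. By Claim 1, the corner term $E_2^{a,b}$ is nonzero and no differential can enter or leave it. So $H^{a+b}(Y,\C)\ne0$. Then $a+b\le2d$, and $b=0$. $\square$
\vspace{0.2cm}

Regard $K$ as a perverse sheaf on $Y$. By Claims 2 and 3, $\Ext^*_{\cP}(K,L_0)=0$. By Verdier duality this means that $H^*(Y,K)=0$.

The perverse sheaf $M_\tau$ is the extension by zero of $\C[d]$ from the open cell, so it is $T'$-equivariant. Since $T'$ is connected, its subobject $K$ is also equivariant. From $H^*(Y,K)=0$ we get $H^*_{T'}(Y,K)=0$. By the localization theorem (\cite{GKM}, \S 6), $H^*_{T'}(\{y\},K_y)$ is then a torsion module over $H^*_{T'}(pt)$ for every fixed point $y$.

Suppose that $K\ne0$, and let $y$ be the fixed point of a cell which is open in the support of $K$. The stalk $K_y$ is nonzero and lies in a single degree. Hence $H^*_{T'}(\{y\},K_y)$ is a nonzero free module. This is a contradiction. $\square$

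\begin{Thm}\label{main}
Let $\lambda$ be dominant and let $I$ be any proper ideal of $U_\lambda$. Then $U_\lambda/I$ has finite global dimension if and only if $\lambda$ is regular and $I=I_\tau$ for some $\tau\subset\Pi_\lambda$. In that case
$$\gldim U_\lambda/I_\tau=n+n_\lambda-2n_\tau .$$
\end{Thm}

{\em Proof}. The conditions are necessary by Proposition \ref{singular}, Lemma \ref{average} and Proposition \ref{necessary}. They are sufficient by Lemmas \ref{average} and \ref{parabolic}. It remains to compute the global dimension of $B:=U_\lambda/I_\tau$.

Put $\omega^q:=\Ext^q_{U_\lambda}(B,U_\lambda)$. This is a Harish-Chandra bimodule which lies in $\cM(B)$. We identify objects of $\cM(U_\lambda)$ with objects of $\cO$ by (A). For a projective object $P$ of $\cO^\tau$ we have $\Hom(P,\omega^q)=\Ext^q_{\cO}(P,\Delta(\lambda))$. Only the component of $P$ in $\cO_\lambda$ contributes, and we regard it as a perverse sheaf on $Y$. The open cell of $G'/B'$ is a bundle of affine spaces of dimension $n_\tau$ over the open cell of $Y$. So $Rp_*j_!\C[n_\lambda]=M_\tau[-n_\tau]$, and
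$$\Hom(P,\omega^q)=\Hom\bigl(p^*P[n_\tau],\,j_!\C[n_\lambda+q]\bigr)=\Hom(P,M_\tau[q-2n_\tau])$$
naturally in $P$. Thus $\omega^q\cong B$ for $q=2n_\tau$, and $\omega^q=0$ otherwise. By change of rings, every $B$-module $E$ satisfies
\begin{equation}\label{shift}
\Ext^i_B(E,B)\cong\Ext^{i+2n_\tau}_{U_\lambda}(E,U_\lambda).
\end{equation}

We now use standard facts on Gelfand--Kirillov dimension. The graded ring of $U_\lambda$ is Gorenstein of dimension $2n$. Hence, for a nonzero finitely generated $E$, we have $\GK\Ext^k_{U_\lambda}(E,U_\lambda)\le2n-k$, and this Ext module is nonzero for $k=2n-\GK E$ (\cite{Bj}). The unique maximal ideal of $U_\lambda$ is $\Ann L_0$, and $\GK(U/\Ann L_0)=2\GK L_0=2(n-n_\lambda)$ (\cite{Ja}, Chapters 9, 10). By Gabber's inequality $2\GK F\ge\GK(U/\Ann F)$ (\cite{KL}, Chapter 9), every nonzero finitely generated $U_\lambda$-module $F$ has $\GK F\ge n-n_\lambda$.

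It follows that $\Ext^k_{U_\lambda}(E,U_\lambda)=0$ for $k>n+n_\lambda$. Now let $E$ be $L_0$, made a right module by the Chevalley anti-automorphism. This anti-automorphism preserves the maximal ideal of $U_\lambda$, so $E$ is a $B$-module, and $\Ext^{n+n_\lambda}_{U_\lambda}(E,U_\lambda)\ne0$. Since $\gldim B$ is finite, it is the largest $i$ such that $\Ext^i_B(E,B)\ne0$ for some finitely generated $E$. The formula follows from (\ref{shift}). $\square$

\begin{Cor}\label{simple}
(1) A simple quotient of $U$ has finite global dimension if and only if its central character is regular.

(2) Let $B$ be a Dixmier algebra with regular central character. Assume that $B$ is a domain, that $B^G=\C$, and that the image $\bar U$ of $U$ in $B$ is simple. Then $\gldim B<\infty$.
\end{Cor}

{\em Proof}. (1) For dominant regular $\lambda$, the maximal ideal of $U_\lambda$ is $I_{\Pi_\lambda}$.

(2) Write $B=\bigoplus B_\chi$ according to the characters $\chi$ of the centre of $G$. The weights of $B_0$ lie in the root lattice. So (A) sends $B_0$ into $\cO_\lambda$, and by Lemma \ref{parabolic} into $\cO_\lambda^{\Pi_\lambda}$. Hence the bimodule $B_0$ is a sum of copies of $\bar U$. As $B^G=\C$, we get $B_0=\bar U$.

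Since $B$ is a domain, the $\chi$ with $B_\chi\ne0$ form a finite group $\Omega$. For $\chi\in\Omega$, the product $B_{-\chi}B_\chi$ is a nonzero ideal of $\bar U$. So we can write $1=\sum_ia_{\chi,i}b_{\chi,i}$ with $a_{\chi,i}\in B_{-\chi}$ and $b_{\chi,i}\in B_\chi$. Thus $B$ is strongly graded, and in particular it is projective over $\bar U$ on both sides. For a $B$-module $E$, the map
$$x\mapsto\frac1{\vert\Omega\vert}\sum_{\chi,i}xa_{\chi,i}\otimes b_{\chi,i}$$
is a $B$-linear section of $E\otimes_{\bar U}B\to E$. Therefore $\gldim B\le\gldim\bar U$. $\square$

\begin{center}
\S\ {\bf 3}. Coverings of nilpotent orbits
\end{center}

Let $X=\mathrm{Spec}\,\C[\tilde O]$ as in the Introduction. We grade $\C[X]$ so that the linear functions on $\g^*$ have degree $2$. A {\em filtered quantization} of $X$ is a filtered algebra $A$ in which commutators lower the degree by $2$, together with a graded Poisson isomorphism $\mathrm{gr}\,A\cong\C[X]$. The comoment map lifts uniquely to a homomorphism $U\to A$ (\cite{Lo}, \cite{LMM}). Then $A$ is a domain, $A^G=\C$, and $A$ is a Dixmier algebra. The map $U\to A$ need not be surjective.

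There is a parabolic subgroup $Q\subset G$, with Levi part $L$ and nilradical $\n_Q$, and there is a covering $X'$ of a nilpotent orbit closure in $\fl$, such that $G\times^Q(\n_Q\times X')$ is a {\bf Q}-factorial terminalization of $X$ (\cite{Ma}, \cite{LMM}). Following \cite{Na}, we call $X'$ the {\em core}. We assume $\h\subset\fl$, and regard the centre $\fk$ of $\fl$ as a subspace of $\h^*$. The universal Poisson deformation of the terminalization is $G\times^Q((\fk+\n_Q)\times X')\to\fk$ (\cite{Na}, \cite{LMM}). Its quantization has the following properties (\cite{Lo}, \S\S 3--5; \cite{LMM}, Chapters 4, 7, 8).
\vspace{0.2cm}

(D) There is a $\C[\fk]$-algebra $A_{\fk}$ with a homomorphism $U\otimes\C[\fk]\to A_{\fk}$ which makes it a finitely generated module. It is isomorphic to $\C[\fk]\otimes\C[X]$ as a module over $\C[\fk]$ and $G$. Its fibres $A_\xi$ ($\xi\in\fk$) are filtered quantizations of $X$, and every filtered quantization is among them. The fibre $A_0$ is called the canonical quantization. Let $A'$ be the canonical quantization of $X'$, and let $\gamma\in\fk^\perp$ be its central character for $[\fl,\fl]$. Then $A_\xi$ has central character $\gamma+\xi$.
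\vspace{0.2cm}

(E) $A_\xi$ is parabolically induced from $A'$. Namely, let $N_Q$ be the unipotent radical of $Q$. The quantum Hamiltonian reduction of $\cD_{G/N_Q}\otimes A'$ by $L$, at the level given by $\xi$, is a quasi-coherent sheaf of algebras $\cA_\xi$ on $G/Q$ with $R\Gamma(\cA_\xi)=A_\xi$. Over each translate of the open cell, $\cA_\xi\cong\cD_{G/Q}\otimes A'$.
\vspace{0.2cm}

We also need the maximality of unipotent ideals (\cite{LMM} for linear classical groups, \cite{MM} in general).
\vspace{0.2cm}

(F) For every covering of a nilpotent orbit, the image of the enveloping algebra in the canonical quantization is a simple algebra.
\vspace{0.2cm}

An ordinary trace with $t(1)=1$ need not exist on $A_\xi$. The Weyl algebra, which quantizes the double covering of the minimal orbit in type $C$, has none. This is why we allowed a twist in \S 1.

\begin{Lem}\label{trace}
Every $A_\xi$ has a twisted trace.
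\end{Lem}

{\em Proof}. Let $t:A_{\fk}\to\C[\fk]$ be the projection onto the $G$-invariants. We use the same letter after any base change.

We first show that the form $t(ab)$ is nondegenerate on $A_0$. Let $\bar U$ be the image of $U$ in $A_0$, and put $J:=\{a\mid t(A_0a)=0\}$. This is a $G$-stable left ideal, so $J\cap\bar U$ is a two-sided ideal of $\bar U$. It does not contain $1$, and hence it is zero by (F). Suppose that $0\ne a\in J$. Since $A_0$ is a noetherian left $\bar U$-module, there is a nontrivial relation $\sum_ku_ka^k=0$ with $u_k\in\bar U$. Cancelling a power of $a$, we may assume that $u_0\ne0$. Then $u_0\in J\cap\bar U$, a contradiction. So $J=0$. The other radical is zero in the same way.

Take a line in $\fk$ through $0$ and $\xi$. (If $\fk=0$, the construction of $\sigma$ below applies directly to $A_0$.) Let $R$ be the local ring of the line at $\xi$, with uniformizer $u$ and fraction field $F$. Let $A_R\subset A_F$ be the corresponding base changes. The $G$-isotypic components of $A_{\fk}$ are free of finite rank, and $t(ab)$ pairs the component of $V$ only with that of $V^*$. The determinant of this pairing is nonzero at $0$, so the pairing is perfect over $F$. Hence there is a unique $F$-linear bijection $\sigma$ of $A_F$ with $t(ab)=t(b\sigma(a))$. It is an algebra automorphism, because
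$$t(b\,\sigma(aa'))=t(aa'b)=t(a'b\,\sigma(a))=t(b\,\sigma(a)\sigma(a')).$$
It fixes the image of $U$, because $t$ kills $[\g,A_F]$.

We claim that $\sigma$ preserves $A_R$. As $A_R$ is finitely generated over $U\otimes R$, there is an $m\ge0$ with $\sigma(A_R)\subset u^{-m}A_R$. Suppose that $a\in A_R$ and $\sigma(a)=u^{-k}b$ with $k>0$ and $b\in A_R\setminus uA_R$. Since $A_R/uA_R=A_\xi$ is a domain, $b^{m+1}\notin uA_R$. Then $\sigma(a^{m+1})\notin u^{-m}A_R$, a contradiction. The same argument applies to $\sigma^{-1}$. Reducing $(t,\sigma)$ modulo $u$, we get a twisted trace on $A_\xi$. $\square$

\begin{Thm}\label{cover}
A filtered quantization of $X$ has finite global dimension if and only if its central character is regular.
\end{Thm}

{\em Proof}. Regularity is necessary by Lemma \ref{trace} and Proposition \ref{singular}. For the converse we follow the usual passage from derived localization to finite global dimension (cf.\ \cite{HS}, \cite{MN}). Assume that $\gamma+\xi$ is regular, and write $A:=A_\xi$, $\cA:=\cA_\xi$.

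Then $\gamma$ is regular for $\fl$. By (F) and Corollary \ref{simple} (2), $\gldim A'<\infty$. Cover $G/Q$ by $r$ translates of the open cell, and let $Z$ be any intersection of some of them. The order of differential operators filters $\cA(Z)\cong\cD(Z)\otimes A'$, with graded algebra $\C[T^*Z]\otimes A'$. Hence
$$\gldim\cA(Z)\le d_1:=2\dim G/Q+\gldim A' .$$

Let $\pi$ be the projection from the full flag variety of $G$ to $G/Q$. Let $\cD_\mu$ be the sheaf of twisted differential operators on the full flag variety with global sections $U_\mu$. We choose $\mu$ in the orbit of $\gamma+\xi$ under the Weyl group of $L$, in such a way that $\cD_\mu$ is dominant along the fibres of $\pi$. By \cite{BB1}, applied to the fibres, $\pi_*$ has no higher derived functors on quasi-coherent $\cD_\mu$-modules, and it is an equivalence onto the quasi-coherent $\pi_*\cD_\mu$-modules.

The sheaf $\pi_*\cD_\mu$ is what one obtains by replacing $A'$ in (E) with $U([\fl,\fl])_\gamma$. So the map $U([\fl,\fl])_\gamma\to A'$ gives a homomorphism $\pi_*\cD_\mu\to\cA$. We can therefore regard a complex of $\cA$-modules as a complex of $\cD_\mu$-modules, with the same $R\Gamma$ and with cohomology in the same degrees.

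Put $d_0:=\gldim U_\mu<\infty$. Since $\mu$ is regular, $R\Gamma$ and $\cD_\mu\otimes^L_{U_\mu}-$ are inverse equivalences of the bounded derived categories (\cite{BB2}). Both functors have finite cohomological dimension, so this remains true for complexes bounded above.

Let $E$ be a left $A$-module and put $\cE:=\cA\otimes^L_AE$. Using a free resolution and (E), we see that $R\Gamma(\cE)=E$. Hence $\cE$, as a complex of $\cD_\mu$-modules, is $\cD_\mu\otimes^L_{U_\mu}E$. Its cohomology lies in degrees $[-d_0,0]$. For any left $\cA(Z)$-module $H$ we get
$$\Ext^i_A(E,H)=\Ext^i_{\cA(Z)}(\cE(Z),H)=0\qquad(i>d_0+d_1).$$
Let $E'$ be another left $A$-module. Represent $\cA\otimes^L_AE'$ by a complex of quasi-coherent $\cA$-modules in degrees $[-d_0,0]$, and take its \v Cech complex. This shows that $E'$ is quasi-isomorphic to a complex in degrees $[-d_0,r-1]$ whose terms are finite sums of such modules $H$. Therefore $\Ext^i_A(E,E')=0$ for $i\ge d_0+d_1+r$. $\square$

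\begin{Cor}\label{walls}
$X$ has a filtered quantization of finite global dimension if and only if the central character $\gamma$ of its core is regular for $\fl$. In that case $\gldim A_\xi=\infty$ exactly on the affine hyperplanes
$$\langle\gamma+\xi,\alpha^\vee\rangle=0\qquad(\alpha\in\Phi\ \mbox{not a root of}\ \fl).$$
\end{Cor}

{\em Proof}. The function $\xi\mapsto\langle\gamma+\xi,\alpha^\vee\rangle$ is constant on $\fk$ exactly when $\alpha$ is a root of $\fl$. Now apply Theorem \ref{cover} and (D). $\square$

\begin{center}
\S\ {\bf 4}. Examples
\end{center}

\begin{Example}
Let $\g=sl(m)$ and $\lambda=\rho$. The primitive ideals of $U_\rho$ correspond to the involutions in the symmetric group $S_m$. By Theorem \ref{main}, only $2^{m-1}$ of the quotients have finite global dimension. The first exceptions occur for $m=4$, where there are ten primitive ideals.

To see one of them, take $\tau=\{\alpha_1,\alpha_3\}$. Then $Y=Gr(2,4)$, and the complement of the open cell is a quadric cone of dimension $3$. The perverse sheaf $M_\tau$ has three composition factors: the constant sheaf, the intersection complex of the cone, and the skyscraper sheaf $K$ at the vertex. The quotient $M=M_\tau/K$ corresponds to a primitive ideal $I$ attached to the minimal orbit. We have $f_0=f_5=1$, and the other $f_q$ vanish. So (\ref{ss}) is a Gysin sequence with fibre $S^5$, and $\Ext^*_{\cO(I)}(L_0,L_0)$ is infinite dimensional and eventually $6$-periodic.
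\end{Example}

\begin{Example}\label{joseph}
Let $\g$ be simple and not of type $A$, and let $J$ be the Joseph ideal. It is a maximal ideal, and $U/J$ quantizes the closure of the minimal orbit. By \cite{Jo} its central character is as follows, where the fundamental weights $\varpi_i$ are numbered as in Bourbaki.
\begin{center}
\begin{tabular}{ll|ll}
$B_m$ $(m\ge3)$ & $\rho-\frac12\varpi_{m-2}-\frac12\varpi_{m-1}$ & $D_m$ & $\rho-\varpi_{m-2}$\\
$C_m$ & $\rho-\frac12\varpi_m$ & $E_6$, $E_7$, $E_8$ & $\rho-\varpi_4$\\
$F_4$ & $\rho-\frac12\varpi_1-\frac12\varpi_2$ & &\\
$G_2$ & $\rho-\frac23\varpi_2$ & &
\end{tabular}
\end{center}
The weights on the left are regular and those on the right are singular. Hence $U/J$ has finite global dimension if and only if $\g$ is not simply laced.

In types $B_m$ $(m\ge3)$, $F_4$ and $G_2$, the minimal orbit is simply connected and its closure has an isolated factorial terminal singularity. So it has no symplectic resolution, and it is not a quotient singularity. Its quantization nevertheless has finite global dimension.
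\end{Example}

\begin{Example}
Let $X$ be associated with the universal covering of $O_{[6^2,4^2]}\subset sp(20)$. By \cite{Na}, Example 19, we have $L=GL(4)\times GL(1)\times GL(3)\times Sp(4)$, and the core is a point. Thus $\gamma$ is the half sum of the positive roots of $\fl$. For $\xi=(a,b,c)$,
$$\gamma+\xi=\Bigl(a+\tfrac32,\ a+\tfrac12,\ a-\tfrac12,\ a-\tfrac32,\ b,\ c+1,\ c,\ c-1,\ 2,\ 1\Bigr).$$
This weight is singular when a coordinate vanishes or two coordinates agree up to sign. By Corollary \ref{walls}, $A_\xi$ has infinite global dimension exactly on the following $51$ planes:
$$a\in\{0,\pm\tfrac12,\pm1,\pm\tfrac32,\pm\tfrac52,\pm\tfrac72\},\qquad b\in\{0,\pm1,\pm2\},$$
$$c\in\{0,\pm\tfrac12,\pm1,\pm2,\pm3\},\qquad b\pm c\in\{0,\pm1\},$$
$$a\pm b\in\{\pm\tfrac12,\pm\tfrac32\},\qquad a\pm c\in\{\pm\tfrac12,\pm\tfrac32,\pm\tfrac52\}.$$
\end{Example}

\end{document}
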